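\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\Q}_p}
\newcommand{\K}{\mathcal{K}}
\newcommand{\FL}{\mathcal{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propn}[theorem]{Proposition}
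\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{openproblem}[theorem]{Open Problem}

\title{Algebraic independence of the $\sharp/\flat$ $p$-adic $L$-functions of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At a good supersingular prime $p$, Sprung wrote the two classical $p$-adic $L$-functions of an elliptic curve in terms of two Iwasawa functions $L_p^\sharp,L_p^\flat$ and four half-logarithms. We prove that for $a_p\neq0$ these six functions are algebraically independent, so that his two identities account for all algebraic relations. At every supersingular prime, each of $L_p^\sharp$ and $L_p^\flat$ is transcendental, and for $p\le 3$ it remains so modulo $p$. We also show that for $a_p\ne0$ the local conditions of the two Selmer groups are not generated by points, which answers a question of Sprung.
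\end{abstract}

\section{Introduction}

At a good ordinary prime, the $p$-adic $L$-function that Mazur and Swinnerton-Dyer attached to an elliptic curve $E/\Q$ is a single power series with bounded coefficients. At a good supersingular prime there are two $p$-adic $L$-functions, due to Amice, V\'elu and Vi\v{s}ik, and their coefficients are unbounded. Pollack \cite{pollack} traced them back to two bounded series when $a_p=0$, and Sprung \cite{sprung} did so in general. For $a_p\neq0$, his two series interpolate special values only jointly, which makes it hard to say anything about either of them. He proved that at least one is nonzero and conjectured that both are. This article shows that there is no algebraic relation between them at all.

More precisely, write $\Z_p^\times=\Delta\times\Gamma$ with $\Gamma=1+2p\Z_p$, and identify $\Z_p[[\Gamma]]$ with $\Z_p[[X]]$ by sending a topological generator $\gamma$ to $1+X$. \emph{We always take for $\gamma$ a positive rational number}, such as $1+2p$. Let $\eta$ be a character of $\Delta$. The main theorem of \cite{sprung} states that for each of the two roots $\alpha,\overline\alpha$ of $Y^2-a_pY+p$,
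\begin{equation}\label{sprungid}
L_p(E,\alpha,\eta,X)=L_p^\sharp(E,\eta,X)\log_\alpha^\sharp(1+X)+L_p^\flat(E,\eta,X)\log_\alpha^\flat(1+X).
\end{equation}
Let $G$ be the group of positive rational numbers in $\Gamma$, and let $\K$ be the field generated over $\Q_p$ by the series $[r]=(1+X)^{\log_pr/\log_p\gamma}$ for $r\in G$. It contains $\Q_p(X)$, and all Euler factors away from $p$ are algebraic over it. We sharpen Sprung's theorem as follows.

\begin{theorem}\label{A}
Let $p$ be a good supersingular prime with $a_p\neq0$, and let $\eta$ be any character of $\Delta$. Then the six functions
\[L_p^\sharp(E,\eta,X),\quad L_p^\flat(E,\eta,X),\quad \log_\alpha^\sharp,\quad\log_\alpha^\flat,\quad\log_{\overline\alpha}^\sharp,\quad\log_{\overline\alpha}^\flat\]
are algebraically independent over $\C_p\K$, and in particular over $\C_p(X)$. Thus the two identities \eqref{sprungid} generate all polynomial relations among the eight functions occurring in them.
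\end{theorem}

The next two theorems allow $a_p=0$.

\begin{theorem}\label{B}
For every good supersingular prime $p$ and every $\eta$, each of $L_p^\sharp(E,\eta,X)$ and $L_p^\flat(E,\eta,X)$ is transcendental over $\K$.
\end{theorem}

\begin{theorem}\label{C}
Let $p$ be a good supersingular prime and $*\in\{\sharp,\flat\}$. If $p\le3$, then for every $\eta$ the series $L_p^*(E,\eta,X)$, divided by its content, is transcendental modulo $p$ over the field $\F_p(G)$ generated by the $[r]$. Moreover it satisfies no nontrivial linear differential equation over $\K$. If $p\geq5$, the transcendence modulo $p$ holds for at least one even and at least one odd $\eta$.
\end{theorem}

In particular, the nonvanishing hypothesis can be dropped from the results of \cite{sprung} on Selmer groups. In Section \ref{selmer} we extend the cotorsion statement to every local condition cut out by an algebraic combination of the Coleman maps when $a_p\ne0$. We also give a negative answer to \cite[Open Problem 7.22]{sprung}.

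These results fall short in two respects. First, we do not prove algebraic independence when $a_p=0$. Our proof uses the normalization of \cite{sprung} in an essential way, and for the same reason it does not cover the completed pair of \cite{sprung2}. Second, we do not obtain every $\eta$ in Theorem \ref{C} when $p\geq5$. Our method could only do so by proving the conjecture of Perrin-Riou and Pollack that the $\mu$-invariants vanish.

Earlier work on the pair has gone in other directions. Pollack showed that both functions are nonzero when $a_p=0$, and Sprung did so when $L(E,\overline\eta,1)\neq0$ \cite[Proposition 6.14]{sprung}. Castella, Liu and Wan \cite{clw} prove cases of the signed main conjectures which allow $a_3\ne0$. The vanishing of the $\mu$-invariants for large $p$ is the subject of \cite{greenbergconj} and \cite{pt}. For the Kubota--Leopoldt series modulo $p$, irrationality and linear independence were studied by Sinnott \cite{sinnott} and by Angl\`es and Ranieri \cite{ar}, and Sun \cite{sun} derived transcendence from Borel's normality conjecture. We know of no earlier transcendence theorem for the $\sharp/\flat$ functions.

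\medskip
\noindent\textbf{Overview.}
Theorem \ref{A} comes from playing two facts against each other. The first is that a modular symbol modulo $p$ belonging to $E$ cannot vanish at the cusps $a/p^n$ for all $a$ in an open subset of $\Z_p^\times$, unless it is zero. The idea of proving nonvanishing modulo $p$ by generating homology with such cusps is that of Kim and Sun \cite{kimsun}. The new point is that an arbitrarily small open set suffices. This is incompatible with algebraicity and gives Theorem \ref{C}.

The second fact concerns the functional equation. Sprung \cite{sprung2} completed his pair so that each member has its own. For the original pair, the functional equation mixes the two members by a matrix $M$, and we show that for $a_p\ne0$ this matrix carries no algebraic line to an algebraic line. An algebraic relation between $L_p^\sharp$ and $L_p^\flat$ would therefore produce a second, independent one, and both functions would be algebraic over $\K(M)$. But $M$ satisfies a Frobenius equation, so it contributes nothing transcendental modulo $p$. This contradicts Theorem \ref{C}.

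Section \ref{seq} relates the pair to Mazur--Tate elements. Sections \ref{symbols} and \ref{modp} prove Theorem \ref{C}. Section \ref{matrix} constructs $M$, and Section \ref{main} proves Theorems \ref{A} and \ref{B}. Section \ref{selmer} treats the Selmer groups.

\section{The sequence $y_n$}\label{seq}

\noindent\textbf{Notation.}
Throughout, $p$ is a good supersingular prime for $E$, and $N_E$ is the conductor. By the Hasse bound, $a_p\neq0$ forces $p\le3$ and $a_p=\pm p$. As in \cite{sprung}, we fix embeddings of $\overline\Q$ into $\C$ and $\C_p$, and put $N=n+1$ for odd $p$ and $N=n+2$ for $p=2$. We write $\Lambda=\Z_p[[X]]$, and $\FL$ for its fraction field. We put $T=1+X$ and evaluate functions in the variable $T$. Let $\Phi_n$ be the $p^n$th cyclotomic polynomial in $T$, of degree $d_n=p^n-p^{n-1}$, and let $\omega_n=T^{p^n}-1$. The substitutions $T\mapsto T^p$ and $T\mapsto T^{-1}$ are denoted $\varphi$ and $\iota$. For $a\in\Z_p^\times$, let $[a]\in\Lambda$ be the image of its component in $\Gamma$. The group ring $\F_p[\Gamma]$ injects into $\F_p[[X]]$. A bar over an element of $\Lambda$ denotes reduction modulo $p$.

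\begin{definition}
Put $e_1=\binom10$, $e_2=\binom01$, and
\[C_n=\mat{a_p}{1}{-\Phi_n}{0},\qquad C=\mat{a_p}{1}{-p}{0},\qquad P_n=C_1\cdots C_n,\qquad P_0=I.\]
For a row vector $v=(v^\sharp,v^\flat)$, define $y_n=y_n(v)$ by
\[y_0=v^\flat,\qquad y_1=v^\sharp,\qquad y_{n+1}=a_py_n-\Phi_ny_{n-1}.\]
Thus $y_n=vP_{n-1}e_1$ for $n\geq1$. Note that $C_{n+1}=\varphi(C_n)$.
\end{definition}

\begin{observation}\label{obs}
Let $\zeta$ have order $p^j>1$. Then $C_i(\zeta)$ is invertible for $i<j$, we have $C_j(\zeta)=e_1(a_p,1)$, and $C_i(\zeta)=C$ for $i>j$.
\end{observation}

The matrix $\mathcal H_n$ of \cite{sprung} equals $-P_{n-1}\diag(1,\Phi_n)$. Let $\zeta$ have order $p^n>1$, and let $\psi$ be the character of conductor $p^N$ given by $\psi(a)=\eta(a)\cdot[a](\zeta)$. Then \cite[Theorem 6.2 and Proposition 6.5]{sprung} say that
\begin{equation}\label{interp}
y_n\big(L_p^\sharp(E,\eta,X),L_p^\flat(E,\eta,X)\big)(\zeta)=-\frac{p^N}{\tau(\overline\psi)}\,\frac{L(E,\overline\psi,1)}{\Omega_E^{\eta(-1)}}.
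\end{equation}
By \cite[Lemma 4.4 and Definition 6.8]{sprung}, the limit
\[H=\lim_{n\to\infty}P_nC^{-n}\]
converges on the open unit disc, and the matrix of the four half-logarithms is $H$ times an invertible constant matrix. We have $\det H=(\log_pT)/X$.

We say that odd integers \emph{belong to} $\sharp$ and even integers to $\flat$. Put $q_0=q_1=0$ and $q_{n+1}=q_{n-1}+d_n$. Since $p\mid a_p$,
\begin{equation}\label{red}
\overline{y_n}=\pm X^{q_n}\overline{v^*}\qquad\text{if $v\in\Lambda^2$ and $n$ belongs to $*$.}
\end{equation}
By induction $q_n\le p^n/(p+1)$, so $d_n-q_n\to\infty$. Also $q_n\equiv q_j\pmod{p^j}$ if $n\geq j$ and $n\equiv j\pmod 2$.

The following is a weak form of the estimates in \cite{sprung2}.

\begin{lemma}[Nonvanishing Lemma]\label{nonvan}
Let $0\neq v\in\Lambda^2$. Then $\Phi_n\nmid y_n(v)$ for infinitely many $n$. If $a_p\neq0$, this holds for all large $n$.
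\end{lemma}

\begin{proof}
We may assume $\overline v\neq0$. Let $n$ be large and belong to $*$. If $\overline{v^*}\ne0$, then $\overline{y_n}$ has $X$-adic order less than $d_n$ by \eqref{red}, so $\Phi_n\nmid y_n$. Now suppose $\overline{v^*}=0$ and $a_p=\pm p$. Then $p$ divides $y_n$ and $y_{n-2}$, and
\[y_n/p=\pm y_{n-1}-\Phi_{n-1}\,y_{n-2}/p.\]
By the first case, $\overline{y_{n-1}}$ has order less than $d_{n-1}$. So $\overline{y_n/p}$ has that same order, and again $\Phi_n\nmid y_n$.
\end{proof}

Let $\xi^\pm$ be the plus and minus modular symbols of $E$, each multiplied by a rational number so that it takes values in $\Z_p$ and is nonzero modulo $p$. The Mazur--Tate elements are
\[\theta_n(\eta)=\sum_{a\in(\Z/p^N\Z)^\times/\pm1}\eta(a)\,\xi^{\eta(-1)}\{\infty,a/p^N\}\,[a]\ \in\Lambda/\omega_n.\]
We use three standard facts \cite[Chapter 1]{mt}.
\begin{enumerate}
\item[(i)] For $\zeta$ of order $p^n>1$, the value $\theta_n(\eta)(\zeta)$ is the right side of \eqref{interp} times a constant $c_\eta\in\Q^\times$.
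\item[(ii)] For $n\geq1$, we have $\theta_{n+1}\equiv a_p\theta_n-\Phi_n\theta_{n-1}\pmod{\omega_n}$.
\item[(iii)] If $\eta^2=1$, then $\theta_n(\eta)^\iota=\kappa\,\theta_n(\eta)$, where $\kappa=\pm[N_E]$ does not depend on $n$.
\end{enumerate}
Put $\LL_\eta=c_\eta\big(L_p^\sharp(E,\eta,X),L_p^\flat(E,\eta,X)\big)$.

\begin{lemma}[Congruence Lemma]\label{cong}
We have $\LL_\eta\in\Lambda^2$, and $y_n(\LL_\eta)\equiv\theta_n(\eta)\pmod{\omega_n}$ for $n\geq1$.
\end{lemma}

\begin{proof}
Choose $k\geq0$ minimal with $p^k\LL_\eta\in\Lambda^2$. Let $\zeta$ have order $p^j>1$. The sequences $y_n(\zeta)$ and $\theta_n(\zeta)$, for $n\geq j$, agree at $n=j$ by (i). They satisfy the same recursion by (ii), and $\Phi_j(\zeta)=0$, so they are equal. Hence $y_n-\theta_n\in p^{-k}(\omega_n/X)\Lambda$, and its value $s_n$ at $T=1$ lies in $p^{n-k}\Z_p$. But $(s_{n+1},s_n)=(s_n,s_{n-1})C$ and $C^2/p\in\GL_2(\Z_p)$, which forces $s_n=0$.

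So $p^ky_n\equiv p^k\theta_n\pmod{\omega_n\Lambda}$. If $k>0$, then $X^{p^n}$ divides the reduction of $y_n(p^k\LL_\eta)$ for all $n$. This contradicts \eqref{red} and the minimality of $k$.
\end{proof}

\section{Modular symbols with $p$-power denominators}\label{symbols}

A \emph{symbol} is a homomorphism $\xi$ from the divisors of degree zero on $\mathbb P^1(\Q)$ to $\F_p$. For $g\in\GL_2^+(\Q)$ we put $(\xi|g)\{r,s\}=\xi\{gr,gs\}$.

\begin{definition}\label{belongs}
A symbol $\xi$ \emph{belongs to $E$} if there is an integer $B\geq1$ such that $\xi$ is invariant under the principal congruence subgroup $\Gamma(B)$, and $\sum_g\xi|g=a_\ell\,\xi$ for every prime $\ell\equiv1\pmod B$. Here $g$ runs over $\ell+1$ matrices congruent to $I$ modulo $B$ which represent the integral matrices of determinant $\ell$ modulo $\SL_2(\Z)$ on the left.
\end{definition}

The reductions of $\xi^\pm$ belong to $E$. We may replace $B$ by a multiple, so the symbols belonging to $E$ form a vector space. This space is stable under $\GL_2^+(\Q)$. Indeed, if $\delta$ is integral of determinant $d>0$, then $g\mapsto\delta g\delta^{-1}$ maps $\Gamma(Bd)$ into $\Gamma(B)$, and maps a set of representatives for $Bd$ to one for $B$.

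\begin{lemma}[Cusp Lemma]\label{cusp}
Suppose that $\xi$ belongs to $E$, and that for some $B$ we have $\xi\{\infty,g\infty\}=0$ for all $g\in\Gamma(B)$. Then $\xi=0$.
\end{lemma}

\begin{proof}
This is the argument of Manin and Drinfeld. Enlarge $B$ so that $p\mid B$ and $B$ is as in Definition \ref{belongs}. For $g\in\Gamma(B)$ the value $\xi\{r,gr\}$ does not depend on $r$, so it is zero. Thus $\xi\{r,s\}$ depends only on the classes of $r$ and $s$ modulo $\Gamma(B)$. A matrix $g$ as in Definition \ref{belongs} sends a primitive vector to $1$ or $\ell$ times a primitive vector congruent to it modulo $B$. So $g$ preserves these classes, and $a_\ell\,\xi=(\ell+1)\xi=2\xi$.

The Galois module $E[p]$ is absolutely irreducible \cite[Proposition 12]{serre}. So the commutator subgroup of the Galois image is a nontrivial normal subgroup, which cannot be unipotent. It therefore contains an element of trace different from $2$. By Chebotarev's theorem there is a prime $\ell\equiv1\pmod B$ with $a_\ell\not\equiv2\pmod p$.
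\end{proof}

Put $R=\Z[1/p]$ and $l(y)=\smat10y1$. We need the following theorem: for any integer $B\geq1$, the matrices $\smat1y01$ and $l(y)$ with $y\in BR$ generate a subgroup of $\SL_2(R)$ which contains some $\Gamma(B')$. The subgroup has finite index by Vaser\v{s}te\u{\i}n \cite{vaserstein} and Liehl \cite{liehl}, and $\SL_2(R)$ has the congruence subgroup property \cite{serrecsp}.

\begin{propn}[Continuation Proposition]\label{cont}
Let $\xi$ belong to $E$ and be invariant under $\Gamma_0(D)$, where $p\nmid D$. Let $U\subset\Z_p^\times$ be open and nonempty, and let $\epsilon\in\{0,1\}$. Suppose that
\[\xi\{\infty,a/p^n\}=0\quad\text{for all integers $a\in U$ and all $n\geq n_0$ with $n\equiv\epsilon\!\!\pmod 2$.}\]
Then $\xi=0$.
\end{propn}

\begin{proof}
Fix a positive integer $x\in U$. Put $B=Dx^2$ and $\delta=l(p^\epsilon/x)$. Let $g\in\SL_2(R)$ be congruent to $I$ modulo $B$. We first show that
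\begin{equation}\label{edge}
\xi(\delta g\{0,\infty\})=\xi(g\{0,\infty\}).
\end{equation}
The denominator of $g\infty$ is divisible by $D$, so $g=hb$ with $h\in\Gamma_0(D)$ and $b\in\SL_2(R)$ upper triangular. The matrix $b$ acts by $z\mapsto p^{-2k}(z+s)$ with $k\in\Z$ and $s\in R$. For large $n\equiv\epsilon\pmod2$, the hypothesis gives
\[\xi(g\{\infty,x/p^n\})=\xi\{\infty,(x+sp^n)/p^{n+2k}\}=0.\]
Since $l(p^n/x)\{0,\infty\}=\{0,\infty\}+\{\infty,x/p^n\}$, it follows that
\[\xi(g\,l(p^n/x)\{0,\infty\})=\xi(g\{0,\infty\}).\]
Choose such an $n$ with $p^n\equiv p^\epsilon\pmod B$. Then
\[g\,l(p^n/x)\,g^{-1}=I+\frac{p^n}x\,g\smat0010g^{-1}\ \in\ \delta+Dx\,\mathrm M_2(R).\]
So $g\,l(p^n/x)g^{-1}\delta^{-1}$ lies in $I+D\,\mathrm M_2(R)$. For large $n$ it is also $p$-integral, and hence lies in $\Gamma_0(D)$. This proves \eqref{edge}.

Now let $g$ be a word in the matrices $\smat1y01$ and $l(y)$ with $y\in BR$. The former fix $\infty$, and for the latter
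\[\{g\infty,g\,l(y)\infty\}=g\,l(y)\{0,\infty\}-g\{0,\infty\}.\]
By \eqref{edge} and induction on the length of the word, $\xi|\delta-\xi$ vanishes on $\{\infty,g\infty\}$. By the theorem quoted above, this holds for all $g$ in some $\Gamma(B')$. The Cusp Lemma \ref{cusp} gives $\xi|\delta=\xi$.

Thus $\xi$ is invariant under $\delta^x=l(p^\epsilon)$ and $l(D)$, hence under $l(1)$, hence under $\SL_2(\Z)$. The homomorphism $g\mapsto\xi\{\infty,g\infty\}$ on $\SL_2(\Z)$ kills the two parabolic generators. Since $\SL_2(\Z)$ is transitive on cusps, $\xi=0$.
\end{proof}

\section{Transcendence modulo $p$}\label{modp}

Fix a sign $\pm$ and $*\in\{\sharp,\flat\}$. Let $\LL$ and $\theta_n$ be the averages of $\LL_\eta$ and $\theta_n(\eta)$ over the $\#\Delta/2$ characters with $\eta(-1)=\pm1$. This number is prime to $p$, and it equals $1$ if $p\le3$. Let $L\in\F_p[[X]]$ be the reduction of the $*$-entry of $\LL$. By \eqref{red} and the Congruence Lemma \ref{cong}, for $n\geq1$ belonging to $*$,
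\begin{equation}\label{thetaL}
\overline{\theta_n}=\sum_{a\in\Gamma/\Gamma^{p^n}}\overline{\xi^\pm}\{\infty,a/p^N\}\,[a]\ \equiv\ \pm X^{q_n}L\pmod{X^{p^n}}.
\end{equation}

We have $\F_p((X))=\bigoplus_{0\le b<p^j}T^b\,\F_p((X^{p^j}))$. For the coset $U=\gamma^b\Gamma^{p^j}$, let $\Res_U$ be the projection to the $b$th summand. It is linear over the $p^j$th powers. On $\F_p[[\Gamma]]$ it is the restriction of measures to $U$.

\begin{lemma}[Support Lemma]\label{support}
If $P\in\F_p[G]$ is nonzero and $U$ is a coset of some $\Gamma^{p^j}$, then $\Res_U(PL)\neq0$.
\end{lemma}

\begin{proof}
First, $L\neq0$. Otherwise \eqref{thetaL} and Proposition \ref{cont} would give $\overline{\xi^\pm}=0$.

Suppose $\Res_U(PL)=0$. Shrinking $U$, we may assume that $j$ belongs to $*$. Put $P'=X^{p^j-q_j}P$. This lies in $\F_p[G]$ because $\gamma\in G$. For $n\geq j$ belonging to $*$, the exponent $p^j-q_j+q_n$ is divisible by $p^j$. So \eqref{thetaL} shows that the coefficient of $[a]$ in $P'\overline{\theta_n}$ vanishes for every $a\in U$.

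After translating $P$ and $U$ by an element of $G$, we can write $P'=\sum_rc_r[r]^{-1}$ with all $r\in G$ integers. The coefficient of $[a]$ in $P'\overline{\theta_n}$ is then $\xi\{\infty,a/p^N\}$, where
\[\xi=\sum_rc_r\,\overline{\xi^\pm}\,|\diag(r,1).\]
This symbol belongs to $E$ and is invariant under $\Gamma_0(N_E\prod r)$. By Proposition \ref{cont} it is zero. Hence $P'\overline{\theta_n}=0$, and $X^{p^n-q_n}$ divides $P'L$ for all $n$ belonging to $*$. So $P'L=0$, which is impossible in the domain $\F_p[[X]]$.
\end{proof}

\begin{corollary}\label{linind}
For each $j$, the $p^j$ series $\Res_UL$, with $U\in\Gamma/\Gamma^{p^j}$, are linearly independent over $\F_p(G)$.
\end{corollary}

\begin{proof}
Suppose $\sum_U\sum_{r\in G}c_{U,r}[r]\Res_UL=0$ with $c_{U,r}\in\F_p$ and $c_{U_0,r_0}\neq0$. Apply $\Res_V$ with $V=r_0U_0$. We get $\Res_V(PL)=0$ for $P=\sum_rc_{r^{-1}V,r}[r]\neq0$, contrary to the Support Lemma.
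\end{proof}

\begin{propn}\label{trans}
The series $L$ is transcendental over $\F_p(G)$.
\end{propn}

\begin{proof}
Suppose it is algebraic. Let $G'$ be the group of elements of $\Gamma$ that have a $p^k$th power in $G$ for some $k$, and put $F'=\F_p(G')$. Then $G'^p=G'\cap\Gamma^p$, so $F'=\bigoplus_{b<p}T^bF'^p$.

It follows that $L$ is separable over $F'$. For if its minimal polynomial were a polynomial in $Y^p$, we could write it as $\sum_{b<p}T^bf_b(Y)^p$ with $f_b\in F'[Y]$ of smaller degree, and every $f_b(L)$ would vanish.

So $L$ is separable over $F_1=\F_p(G_1)$ for some group $G\subset G_1\subset G'$ with $G_1/G$ finite. The field $F_2=F_1(L)$ is finite over $\F_p(G)$. For each $j$, separability gives $F_2=F_1[L^{p^j}]$. Also $1/h=h^{p^j-1}/h^{p^j}$ for $0\neq h\in\F_p[G_1]$. Hence every element of $F_2$ is a sum of terms $[r]x^{p^j}$ with $r\in G_1$ and $x\in F_2$. For $U\in\Gamma/\Gamma^{p^j}$, the map $\Res_U$ fixes or kills each such term, so $\Res_UL\in F_2$. Once $p^j>[F_2:\F_p(G)]$, this contradicts Corollary \ref{linind}.
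\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Proposition \ref{trans}, the $*$-entry of $\LL_\eta$ is transcendental modulo $p$ for at least one $\eta$ of each sign. For $p\le 3$ there is only one $\eta$ of each sign.

Let $p\le3$ and $\partial=T\,d/dT$. For $i<p^j$, the operator $\binom\partial i$ on $\Lambda$ reduces modulo $p$ to $\sum_{b<p^j}\binom bi\Res_{\gamma^b\Gamma^{p^j}}$. The matrix of these binomial coefficients is unitriangular, so the series $\binom\partial iL$ are linearly independent over $\F_p(G)$ by Corollary \ref{linind}. A homogeneous linear differential equation over $\K$ can be written in terms of the $\binom\partial i$ with coefficients in $\Z_p[G]$, not all divisible by $p$. Its reduction would contradict this independence. An inhomogeneous equation yields a homogeneous one by differentiation.
\end{proof}

\section{Construction and properties of the matrix $M$}\label{matrix}

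\begin{lemma}\label{Mlemma}
The limit $M=\lim_nP_n(P_n^\iota)^{-1}$ exists in $\mathrm M_2(\Lambda)$. It satisfies $M(1)=I$, $\det M=T^{-1}$ and
\begin{equation}\label{frob}
MC_1^\iota=C_1\,\varphi(M).
\end{equation}
\end{lemma}

\begin{proof}
Put $M_n=P_n(P_n^\iota)^{-1}$. Since $\Phi_n^\iota=T^{-d_n}\Phi_n$, we have $C_n(C_n^\iota)^{-1}=\diag(1,T^{d_n})$. Hence
\[M_n-M_{n-1}=P_{n-1}\diag(0,T^{d_n}-1)\,(P_{n-1}^\iota)^{-1}.\]
Now $X\det P_{n-1}^\iota$ is a unit times $\omega_{n-1}$, which divides $T^{d_n}-1$. So the difference lies in $XP_{n-1}\mathrm M_2(\Lambda)$. It tends to zero because $C_iC_{i+1}\equiv0$ modulo $(p,X)$. The remaining claims follow from $M_0=I$, $\det M_n=T^{p^n-1}$ and $M_nC_1^\iota=C_1\varphi(M_{n-1})$.
\end{proof}

\begin{propn}[Functional equation]\label{fe}
If $\eta^2=1$, then $\LL_\eta^\iota=\kappa\,\LL_\eta M$.
\end{propn}

\begin{proof}
Evaluate \eqref{frob} at a primitive $p$th root of unity $\zeta_p$ and apply it to $e_2$. This gives $M(\zeta_p)e_1=e_1$. Iterating \eqref{frob} gives $MP_{n-1}^\iota=P_{n-1}\varphi^{n-1}(M)$. So $MP_{n-1}^\iota e_1$ and $P_{n-1}e_1$ agree at every $\zeta$ of order $p^n>1$. By Lemma \ref{cong} and (iii), at such $\zeta$ we have
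\[(\LL_\eta^\iota-\kappa\LL_\eta M)P_{n-1}^\iota e_1=\theta_n(\eta)^\iota-\kappa\,\theta_n(\eta)=0.\]
Thus $v=(\LL_\eta^\iota-\kappa\LL_\eta M)^\iota$ satisfies $\Phi_n\mid y_n(v)$ for all $n\geq1$. By the Nonvanishing Lemma \ref{nonvan}, $v=0$.
\end{proof}

Give $\FL$ the $p$-adic valuation, with residue field $\F_p((X))$. The subfield $\K$ has residue field $\F_p(G)$. Let $\K(M)\subset\FL$ be generated over $\K$ by the entries of $M$.

\begin{lemma}[Residue Lemma]\label{residue}
The residue field of $\K(M)$ is algebraic over $\F_p(G)$.
\end{lemma}

\begin{proof}
Let $W$ be the $\K$-span of the monomials of degree at most $d$ in the entries of $M$. By \eqref{frob} it is stable under $\varphi$. The reductions of the integral elements of $W$ form an $\F_p(G)$-vector space of dimension at most $\dim_\K W$. It is stable under $x\mapsto x^p$, the reduction of $\varphi$, so its elements are algebraic over $\F_p(G)$. Every element of valuation zero in $\K(M)$ is a quotient of two elements of valuation zero in some such $W$.
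\end{proof}

Put $t=\log_pT$, and embed $\Q_p((X))=\Q_p((t))$ in the algebraically closed field $\mathcal P=\bigcup_m\Qb((t^{1/m}))$. By choosing compatible roots of $p$ and $-1$, extend $\varphi\colon t\mapsto pt$ and $\iota\colon t\mapsto-t$ to $\Qb$-automorphisms of $\mathcal P$. They preserve the algebraic closure $\Omega$ of $\K$ in $\mathcal P$. Note that $\kappa\in\Omega$, since a power of $N_E$ lies in $G$. Let $V\subset\Q_p$ be the $\Q$-span of the numbers $\log_pr/\log_p\gamma$ for $r\in G$. Let $\K_\infty\subset\Omega$ be generated over $\Qb$ by the series $T^x=e^{xt}$ for $x\in V$. These series are linearly independent over $\Qb$.

The next lemma is a version in several variables of the classical fact that algebraic Mahler functions are rational \cite{nishioka}.

\begin{lemma}[Rationality Lemma]\label{rational}
Let $y$ be a finite tuple in $\Omega$ with $\Qb(T,\varphi^2y)=\Qb(T,y)$. Then $y$ has its entries in $\K_\infty$.
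\end{lemma}

\begin{proof}
Choose a finitely generated subgroup $A\ni1$ of $V$ so large that, for $k=\Qb(T^x:x\in A)$, we have $[k(y):k]=[\K_\infty(y):\K_\infty]$. The field $k$ is the function field of a torus, on which $\varphi^2$ is the \'etale isogeny $z\mapsto z^{p^2}$. Let $Z$ be the normalization of the torus in $k(y)$.

By the choice of $A$, the fields $k(y)$ and $\varphi^{-2}(k)$ are linearly disjoint over $k$. So the pullback of $Z$ along the isogeny is irreducible, with function field $k(\varphi^2y)=k(y)$. That is, $Z$ is its own pullback. A reduced equation $f$ for its branch divisor therefore agrees with $\varphi^2(f)$ up to a monomial factor. Comparing Newton polytopes shows that $f$ is a monomial. By purity of the branch locus, $Z$ is \'etale over the torus. It is thus a Kummer cover, and $k(y)\subset\K_\infty$.
\end{proof}

\begin{propn}[Line Proposition]\label{line}
Suppose $a_p\neq0$. Then there is no nonzero $v\in\Omega^2$ for which $vM$ is proportional to a vector in $\Omega^2$.
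\end{propn}

\begin{proof}
Let $\Sigma$ be the set of lines spanned by such vectors, and suppose it is not empty. By \eqref{frob}, it is stable under the injective map $v\mapsto\varphi(v)C_1^{-1}$. If $\#\Sigma\le2$, the square of this map is the identity on $\Sigma$. If $\#\Sigma\geq3$, then $M$ is proportional to a matrix over $\Omega$, and $\det M=T^{-1}$ shows that $M$ has entries in $\Omega$. So one of the two equations
\[\text{(a)}\quad vP_2\text{ is proportional to }\varphi^2(v),\qquad\qquad\text{(b)}\quad M'C_1^\iota=C_1\varphi(M')\]
has a nonzero solution over $\Omega$. Apply the Rationality Lemma \ref{rational} to the slope of $v$, or to the entries of $M'$. It gives a nonzero solution over $\K_\infty$.

Choose a $\Q$-linear map $V\to\Q$ which fixes $1$ and is injective on the finitely many exponents occurring in the numerators and denominators of this solution. Applying it to exponents commutes with $\varphi$ and fixes $T$. We obtain a nonzero solution over $\Qb(S)$, where $S=T^{1/m}$ for some $m$ and $\varphi(S)=S^p$. We show that neither equation has one.

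(a) Write $v$ as a pair of coprime polynomials in $S$. At $S=1$, the vector $v(1)$ is a left eigenvector of $C^2=a_pC-p$, and hence of $C$. Since $Y^2-a_pY+p$ is Eisenstein, the line spanned by $v(1)$ is not defined over $\Q_p$.

For even $n$, iterating (a) shows that $v$ is proportional to $\varphi^n(v)\adj P_n$. Evaluate this at $S=\zeta$, where $\zeta^{p^n}=1$ and $\zeta^m\ne1$. By Observation \ref{obs}, the matrices $P_n(\zeta^m)$ and $\adj P_n(\zeta^m)$ have rank one, and the left kernel of the latter is defined over $\Q$. Hence $v(1)\adj P_n(\zeta^m)\neq0$, and $v(\zeta)$ spans the left kernel of $P_n(\zeta^m)$.

This determines the line $v$ at infinitely many points, so (a) has only one solution in $\mathbb P^1(\Qb(S))$. That solution is then fixed by $\mathrm{Gal}(\Qb/\Q_p)$, contrary to what we found at $S=1$.

(b) Put $M''=M'\diag(T^{p/(p+1)},T^{1/(p+1)})$. Equation (b) becomes
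\[M''\mat{a_pT^{p(p-1)/(p+1)}}{1}{-\Phi_1}{0}=\mat{a_p}{1}{-\Phi_1}{0}\varphi(M'').\]
Expand $M''$ in increasing powers of $T$ at $T=0$, with leading term $ZT^s$. The two displayed matrices are invertible at $T=0$, so $s=ps$ and
\[Z\mat01{-1}0=\mat{a_p}1{-1}0Z.\]
The polynomials $Y^2+1$ and $Y^2-a_pY+1$ are coprime, so $Z=0$. This is a contradiction.
\end{proof}

\begin{remark}
For $a_p=0$ one finds $M=\diag(T^{-p/(p+1)},T^{-1/(p+1)})$, and the proposition is false. This is where our proof of algebraic independence stops in that case.
\end{remark}

\section{The relations among the $p$-adic $L$-functions}\label{main}

\subsection{The case $a_p\ne0$}

\begin{propn}\label{pair}
If $a_p\neq0$, then $L_p^\sharp(E,\eta,X)$ and $L_p^\flat(E,\eta,X)$ are algebraically independent over $\K$.
\end{propn}

\begin{proof}
Here $p\le3$, so $\eta^2=1$. Suppose $f(\LL_\eta)=0$ for an irreducible polynomial $f\in\Omega[x_1,x_2]$. By Proposition \ref{fe}, the vector $\LL_\eta$ is also a zero of
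\[g(x)=f^\iota(\kappa\,xM),\qquad x=(x_1,x_2),\]
where $\iota$ acts on the coefficients. Both polynomials are absolutely irreducible.

If they were proportional, then $M$ would send each line on which the leading form of $f$ vanishes to a line on which that of $f^\iota$ vanishes. These lines are defined over $\Omega$, so the Line Proposition \ref{line} excludes this.

Hence $f$ and $g$ have finitely many common zeros, and the entries of $\LL_\eta$ are algebraic over $\K(M)$. By the Residue Lemma \ref{residue}, their reductions are algebraic over $\F_p(G)$. This contradicts Proposition \ref{trans}.
\end{proof}

For the half-logarithms we use the Galois theory of difference equations \cite[Chapter 1]{vdps}, in the following form. Let $k\subset k'$ be fields of characteristic zero with an automorphism $\sigma$ and the same algebraically closed field of constants. Suppose that $k$ is algebraically closed, and that $k'$ is generated over $k$ by the entries of an invertible matrix $Y$ for which $\sigma(Y)Y^{-1}$ has entries in $k$. Then the $k$-automorphisms of $k'$ commuting with $\sigma$ multiply $Y$ on the right by constant matrices. They form a connected algebraic group, whose dimension is the transcendence degree of $k'/k$ and whose fixed field is $k$.

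\begin{propn}\label{logs}
If $a_p\neq0$, the four entries of $H$ are algebraically independent over $\FL$.
\end{propn}

\begin{proof}
Let $k$ be the algebraic closure of $\FL$ in $\mathcal P$, and put $\sigma=\varphi^{4p}$. The constants of $\mathcal P$ are $\Qb$. We have $\varphi^n(H)=P_n^{-1}HC^n$. Moreover $C^{4p}=p^{2p}I$, since the eigenvalues of $C$ are $\pm(1\pm\sqrt{-1})$ or $\pm(3\pm\sqrt{-3})/2$. So the theory applies to the $3\times3$ matrix $Y=\diag(t^{-1/2}H,\,t^{1/2})$. As $\det(t^{-1/2}H)=1/X$, the Galois group $\mathcal G$ lies in $\SL_2\times\mathbb G_m$. The function $t$ has infinitely many zeros, so it is transcendental over $\FL$. Thus $\mathcal G$ surjects onto $\mathbb G_m$.

Suppose that $\mathcal G$ does not surject onto $\SL_2$. Its image is then connected and solvable, so it has an eigenvector $w\in\Qb^2$. The line spanned by $Hw$ is fixed by $\mathcal G$, so it is defined over $k$. A meromorphic function on the open disc which is integral over $\Lambda$ has no poles and is bounded. Hence $vHw=0$ for some nonzero $v\in(\mathcal O\otimes_{\Z_p}\Lambda)^2$, where $\mathcal O$ is the ring of integers of a finite extension of $\Q_p$. At any $\zeta$ of order $p^n>1$, Observation \ref{obs} turns this into
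\[y_n(v)(\zeta)\cdot(a_p,1)C^{-n}w=0.\]
The second factor cannot vanish for two consecutive $n$, since $(a_p,1)$ is not a left eigenvector of $C$. So $\Phi_n\mid y_n(v)$ for infinitely many $n$. Taking components in a $\Z_p$-basis of $\mathcal O$, we contradict Lemma \ref{nonvan}.

Thus $\mathcal G$ surjects onto $\SL_2$. Its commutator subgroup is then $\SL_2\times1$, so $\dim\mathcal G=4$. Finally, $k(Y)$ is algebraic over $k(H)$, because $t=X\det H$.
\end{proof}

We can now prove Theorem \ref{A}.

\begin{maintheorem}
If $a_p\neq0$, then $L_p^\sharp(E,\eta,X)$, $L_p^\flat(E,\eta,X)$ and the four half-logarithms are algebraically independent over $\C_p\K$. The ideal of polynomial relations over $\C_p\K$ among them and $L_p(E,\alpha,\eta,X)$, $L_p(E,\overline\alpha,\eta,X)$ is generated by the two identities \eqref{sprungid}.
\end{maintheorem}

\begin{proof}
By Propositions \ref{pair} and \ref{logs}, the two Iwasawa functions and the entries of $H$ are algebraically independent over $\K$. They lie in $\Q_p((X))$, which is linearly disjoint from $\C_p$ over $\Q_p$. So they remain independent over $\C_p\K$. The half-logarithms arise from the entries of $H$ by an invertible constant linear substitution. The last claim follows because \eqref{sprungid} expresses the two remaining functions as polynomials in these six.
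\end{proof}

\subsection{The case $a_p=0$}

For $p\le3$, Theorem \ref{B} follows from Theorem \ref{C}. So let $p\geq5$. Put $m=p^{n+1}$. Let $\Av$ denote the average over the $\zeta$ of order $p^n$, and let $\psi$ be the character attached to $\zeta$ and $\eta$ in Section \ref{seq}. Absolute values are now complex, and implied constants do not depend on $n$. The next lemma follows the method of Rohrlich \cite{rohrlich}, with a twist as in \cite{lr}.

\begin{lemma}[Averaging Lemma]\label{average}
Let $r\in G$. As $n\to\infty$, the average $\Av\psi(r)L(E,\overline\psi,1)$ tends to $a_r/r$ if $r$ is an integer, and to $0$ otherwise.
\end{lemma}

\begin{proof}
The functional equation gives
\[L(E,\overline\psi,1)=\sum_{k\ge1}\frac{a_k}k\overline\psi(k)e^{-2\pi k/m^{3/2}}\pm\overline\psi(N_E)\frac{\tau(\overline\psi)^2}m\sum_{k\ge1}\frac{a_k}k\psi(k)e^{-2\pi k/(N_Em^{1/2})},\]
with a sign independent of $\zeta$. We have $|a_k|/k\ll k^{-2/5}$. Also, $\Av\psi(b)=0$ unless $b^{p-1}\equiv1\pmod{m/p}$.

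In the first sum, only the classes $k\equiv r\delta\pmod{m/p}$ with $\delta\in\Delta$ survive the averaging. The least positive member of such a class tends to infinity, unless $\delta=1$ and $r$ is an integer. In that case it is eventually $r$, and contributes $a_r/r$. The other members contribute
\[\ll\sum_{j\geq1}(jm)^{-2/5}e^{-2\pi j/(pm^{1/2})}\ll m^{-1/10}.\]

For the second sum, write $\tau(\overline\psi)^2=\sum_c\overline\psi(c)\mathrm{Kl}(c;m)$, where the Kloosterman sums satisfy $|\mathrm{Kl}(c;m)|\le2m^{1/2}$. For each $k$, at most $p^2$ values of $c$ survive the averaging. So the second sum contributes $\ll m^{-1/2}(m^{1/2})^{3/5}$, which tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B} for $p\ge5$]
Let $L$ be the $*$-entry of $\LL_\eta$, and let $n\ge1$ belong to $*$. Since $a_p=0$, we have $y_n=\pm W_nL$ with $W_n=\Phi_{n-1}\Phi_{n-3}\cdots$. For $\zeta$ of order $p^n$ this gives
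\[L(\zeta)=\pm\theta_n(\eta)(\zeta)/W_n(\zeta)\ \in F(\zeta),\qquad F=\Q(\mu_{p-1})\subset\Q_p.\]
Suppose $\sum_{i\le d}g_iL^i=0$ with $g_i\in\Q_p[G]$ and $g_d\neq0$. Expand the coefficients of the $g_i$ in an $F$-basis of $\Q_p$. The fields $\Q_p$ and $F(\zeta)$ are linearly disjoint over $F$, so each component of the relation vanishes at all these $\zeta$, and hence identically. We may therefore assume $g_i\in F[G]$ and read the relation at $\zeta$ in $\C$. Multiplying by an element of $G$, we may also assume $g_d=\sum_{r\le1}c_r[r]$ with $c_1\neq0$.

The number $g_d(\zeta)L(\zeta)$ is a root of a monic polynomial of degree $d$ with bounded coefficients, so it is bounded. By \eqref{interp},
\[|g_d(\zeta)L(E,\overline\psi,1)|\ll m^{-1/2}|W_n(\zeta)|.\]
The polynomial $W_n$ is a sum of at most $p^{n/2}$ distinct powers $T^i$ with $0\le i<p^n$. Parseval's identity gives $\Av|W_n(\zeta)|\ll m^{1/4}$. Hence $\Av g_d(\zeta)L(E,\overline\psi,1)\to0$. But $[r](\zeta)=\psi(r)$ for $r\in G$, so by Lemma \ref{average} this average tends to $c_1\neq0$.
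\end{proof}

\section{Consequences for the Selmer groups}\label{selmer}

From now on $p$ is odd, as in \cite[Section 7]{sprung}. Put $K_\infty=\Q(\mu_{p^\infty})$ and $k_n=\Q_p(\mu_{p^{n+1}})$. Let $\mathbf H^1_{\mathrm{Iw}}$ be the local Iwasawa cohomology of the Tate module, with Sprung's Coleman map $\Col=(\Col^\sharp,\Col^\flat)$.

\subsection{Cotorsion}

For $0\neq w=(w^\sharp,w^\flat)\in\Lambda^2$, put $\Col^w=w^\sharp\Col^\sharp+w^\flat\Col^\flat$. Let $E^w_\infty$ be the annihilator of $\ker\Col^w$ under the Tate pairing. Let $\X^w$ be the Pontryagin dual of the Selmer group over $K_\infty$ with local condition $E^w_\infty$ at $p$. The choices $w=(1,0)$ and $w=(0,1)$ give the local conditions $E_\infty^\sharp,E_\infty^\flat$ and the modules $\X^\sharp,\X^\flat$ of \cite{sprung}.

\begin{theorem}
Both $\X^\sharp$ and $\X^\flat$ are $\Lambda$-torsion, and the divisibility \cite[Theorem 7.16]{sprung} holds for both of them and every $\eta$. If $a_p\neq0$, then $\X^w$ is $\Lambda$-torsion whenever the entries of $w$ are algebraic over $\K$.
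\end{theorem}

\begin{proof}
Theorem \ref{B} supplies the nonvanishing hypothesis of \cite[Theorems 7.14 and 7.16]{sprung}. For general $w$, the Poitou--Tate sequence used in the proof of the first of these reads
\[\mathbf H^1\longrightarrow\mathbf H^1_{\mathrm{Iw}}/\ker\Col^w\longrightarrow\X^w\longrightarrow\X^0\longrightarrow0.\]
Here $\mathbf H^1$ is the global Iwasawa cohomology, and the dual fine Selmer group $\X^0$ is torsion. The $\eta$-part of the second term embeds in $\Lambda$, and Kato's zeta element maps to $\pm(w^\sharp L_p^\sharp(E,\eta,X)+w^\flat L_p^\flat(E,\eta,X))$. This is nonzero by Proposition \ref{pair}.
\end{proof}

\subsection{The local conditions}

When $a_p=0$, Kobayashi \cite{kobayashi} describes $E_\infty^*$ as $\varinjlim_nE^*(k_n)\otimes\Q_p/\Z_p$ for certain groups of points $E^*(k_n)$. Sprung \cite[Open Problem 7.22]{sprung} asked for such a description in general. There is none.

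\begin{propn}
Suppose $a_p\neq0$, and let $0\ne w\in\Lambda^2$. The points $x\in\bigcup_m\hat E(k_m)$ with $x\otimes\Q_p/\Z_p\subset E^w_\infty$ form a group of finite $\Z_p$-rank, whereas $E^w_\infty$ has infinite $\Z_p$-corank.
\end{propn}

\begin{proof}
Let $c_n\in\hat E(k_n)$ be the points of \cite[Section 2]{sprung}. By \cite[Proposition 5.3]{sprung}, for $z=(z_n)\in\mathbf H^1_{\mathrm{Iw}}$,
\begin{equation}\label{pairing}
\sum_{\sigma\in\mathrm{Gal}(k_n/\Q_p)}(c_n^\sigma,z_n)\,\sigma\equiv-y_n(\Col z)\pmod{\omega_n}.
\end{equation}
The conjugates of the $c_n$ generate all points of the formal group. So an element of $\ker\Col$ is orthogonal to all points, and is therefore a universal norm. These vanish \cite[proof of Lemma 7.10]{sprung}, so $\Col$ is injective. Each $\eta$-part of $\mathbf H^1_{\mathrm{Iw}}$ has rank two, so on it the kernel and the image of $\Col^w$ both have rank one. As $E_\infty^w$ is dual to the image, it has infinite corank.

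Choose $z\in\ker\Col^w$ with all $\eta$-components nonzero. Each character of $\mathrm{Gal}(k_m/\Q_p)$ occurs exactly once in $\hat E(k_m)\otimes\Qb$. By \eqref{pairing} and Lemma \ref{nonvan}, there is an $n_0$, independent of $m$, such that $z_m$ pairs nontrivially with the eigenline of every character of conductor greater than $p^{n_0+1}$. If $x\otimes\Q_p/\Z_p\subset E^w_\infty$, then all conjugates of $x$ are orthogonal to $z_m$. So $x$ has no component in these eigenlines, and it lies in $\hat E(k_{n_0})\otimes\Q_p$.
\end{proof}

\begin{openproblem}
Are $L_p^\sharp(E,\eta,X)$ and $L_p^\flat(E,\eta,X)$ algebraically independent over $\K$ when $a_p=0$? We cannot even show that their quotient is transcendental in that case.
\end{openproblem}

\end{document}
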